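\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{\textsc{Derived invariance of homological motives for equivalences with abelian leaves and for fourfolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A derived equivalence $\Phi:D^b(X)\to D^b(Y)$ of smooth projective complex varieties partitions $X$ into leaves, the general one being a manifold with torsion canonical bundle. We prove that $X$ and $Y$ have isomorphic rational homological motives whenever the general leaf is an abelian variety. This establishes Orlov's conjecture modulo homological equivalence, in every dimension, for varieties of maximal Albanese dimension and for varieties whose canonical or anticanonical Iitaka dimension is at least $\dim X-1$. The proof uses motivic integration and Tate duality, and needs no information on the special leaves.

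We also prove Orlov's conjecture modulo homological equivalence for all varieties of dimension at most four. The standard conjectures are not assumed. Finally, we show that the conjecture of Fu and Vial on Frobenius algebra objects fails for a pair of generalized Kummer fourfolds.
\end{abstract}

\section{Introduction}

Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence between smooth projective complex varieties of dimension $n$. Orlov conjectured that the rational Chow motives of $X$ and $Y$ are isomorphic \cite[Conjecture~1]{Orl05}. Already modulo homological equivalence, this is much stronger than the equality of Hodge numbers predicted by Kontsevich. It asks for mutually inverse algebraic correspondences that preserve the cohomological degree, whereas the Fourier--Mukai transform mixes the degrees.

For varieties of general type, a derived equivalence gives a $K$-equivalence \cite{Kaw02}, to which motivic integration applies. Popa and Schnell proved the invariance of $h^{0,1}$ \cite{PS11}, and Caucci and Pareschi that of all $h^{0,q}$ in maximal Albanese dimension \cite{CP19}. The Hodge numbers of fourfolds are derived invariants \cite{Ant26}; see also \cite{AbuSig}. Abuaf recently proved the invariance of $h^{0,2}$ in general. He also proved that of the homological motive, with its cup product, for stably holomorphically symplectic varieties \cite{Abu26}, extending the case of $K3^{[m]}$-type \cite{MSY26}.

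Our starting point is a geometric invariant of $\Phi$. Consider the equivalence relation on $X$ generated by declaring $x\sim x'$ when the supports of $\Phi(\OO_x)$ and $\Phi(\OO_{x'})$ meet. We call its classes the \emph{leaves} of $\Phi$. Over a dense open set they are the fibres of a smooth projective morphism, and these fibres have torsion canonical bundle (Proposition~\ref{prop:leaves}). We write $h(X)$ for the motive of $X$ with rational coefficients modulo Betti homological equivalence. A point counts as an abelian variety.

\begin{theo}\label{thm:leaves}
If the general leaf of $\Phi$ is an abelian variety, then $h(X)\simeq h(Y)$. In particular, $H^k(X,\Q)\simeq H^k(Y,\Q)$ as Hodge structures for every $k$. The hypothesis holds for every equivalence $\Phi$ in each of the following cases:
\begin{enumerate}
\item $X$ has maximal Albanese dimension;
\item $\kappa(X,K_X)\geq n-1$ or $\kappa(X,-K_X)\geq n-1$.
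\end{enumerate}
\end{theo}

The hypothesis also holds for any relative Fourier--Mukai equivalence between two fibrations in abelian varieties, whatever their singular fibres.

Let us explain the strategy. The class of $X$ is, up to a power of the Lefschetz motive, the motivic volume of its arc space. We compute this volume by integrating first along the leaves. Almost every arc has its generic point in the smooth part of the fibration. Thus we only have to compare the volumes of derived-equivalent torsors under abelian varieties over fields $k((t))$.

Comparing dual abelian fibrations fibre by fibre is the idea of Groechenig, Wyss and Ziegler for Hitchin systems \cite{GWZ20}. We use the motivic version developed by Loeser and Wyss \cite{LW21}. For an abstract equivalence there are three further difficulties. First, the fibration has to be constructed. Second, of two derived-equivalent torsors, one may have a rational point while the other has none \cite{AAFH21}. We use Tate duality to exclude this when the residue field is pseudo-finite, which is enough to compare motives. Third, the measures of $X$ and $Y$ are at first known to agree only up to the absolute value of a function on the base. A codimension estimate on arcs shows that this function is constant.

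In small dimension we can dispense with the hypothesis on the leaves.

\begin{theo}\label{thm:fourfolds}
Derived-equivalent smooth projective complex varieties of dimension at most four have isomorphic rational homological motives.
\end{theo}

The K\"unneth projectors of a fourfold are not known to be algebraic, so we work with indecomposable summands instead of cohomological degrees. Abuaf's homomorphism $\Theta$ controls the summands that carry holomorphic forms of degree at most two. Duality and the Hodge--Riemann relations take care of the others.

For hyperk\"ahler varieties, Fu and Vial conjectured that a derived equivalence yields an isomorphism of rational Chow motives as Frobenius algebra objects \cite[Conjecture~4.7]{FV21}. Such an isomorphism preserves both the cup product and the degree map. The next result disproves this conjecture, and shows that \cite[Theorem~2]{Abu26} cannot be strengthened in this direction.

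\begin{theo}\label{thm:kummer}
Let $A$ be a very general abelian surface with a polarization of type $(1,5)$. The generalized Kummer fourfolds of $A$ and of its dual $\widehat A$ are derived equivalent, but no isomorphism of their graded rational cohomology algebras preserves both the Hodge structures and the degree map.
\end{theo}

These results do not settle the conjectures of Kontsevich and Orlov in general. We prove nothing when $n\geq5$ and the general leaf is not abelian. Moreover, the isomorphisms of Theorems~\ref{thm:leaves} and~\ref{thm:fourfolds} are lifted to Chow motives only under a nilpotence hypothesis.

Section~\ref{sec:leaves} proves Theorem~\ref{thm:leaves}. Sections~\ref{subsec:fourfolds} and~\ref{subsec:kummer} prove Theorems~\ref{thm:fourfolds} and~\ref{thm:kummer}, and Section~\ref{subsec:chow} records the conditional lift.

\section{The leaves of an equivalence and derived invariance of motives}\label{sec:leaves}

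We first construct the fibration by leaves. We then compare the volumes of corresponding fibres, and finally integrate over the base.

\subsection{Construction of the fibration}

\begin{prop}\label{prop:leaves}
There are dense open sets $X^\circ\subset X$ and $Y^\circ\subset Y$, a smooth affine variety $B$, and smooth projective morphisms $f:X^\circ\to B$ and $g:Y^\circ\to B$ with connected fibres, with the following properties.
\begin{enumerate}
\item The fibres of $f$ are leaves of $\Phi$.
\item The functor $\Phi$ and its inverse restrict to equivalences given by perfect kernels on $W=X^\circ\times_BY^\circ$. In particular, $D^b(X_b)\simeq D^b(Y_b)$ for every field-valued point $b$ of $B$.
\item Let $\widetilde W$ be the normalization of the closure of $W$ in $X\times Y$, with projections $p$ and $q$. Then $p^*K_X^{r}\simeq q^*K_Y^{r}$ for some $r>0$.
\end{enumerate}
In particular, the fibres of $f$ have torsion canonical bundle.
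\end{prop}

\begin{proof}
Let $Z\subset X\times Y$ be the support of the kernel. Its two projections are surjective with connected fibres, and the inverse kernel has the transposed support $Z^t$ \cite[Section~6.2]{Huy06}. The leaves are the classes of the relation generated by the proper family of connected subsets of $X$ given by the fibres of $Z\to Y$. The quotient theorem of Campana and Koll\'ar \cite[Theorem~IV.4.16]{Kol96} gives a dense open set $X^\circ$ and a proper morphism $f:X^\circ\to B$ each of whose fibres is a leaf. We shrink $B$ so that it is smooth and affine and $f$ is smooth.

Each fibre of $Z\to Y$ lies either in $X^\circ$ or in its complement. Hence $Y^\circ=Y\setminus Z(X\setminus X^\circ)$ is open, and the part of $Z$ over $X^\circ$ equals the part over $Y^\circ$. The kernel and its inverse therefore restrict to mutually inverse kernels on $X^\circ\times Y^\circ$. Taking $HH^0$ gives
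\[
\OO(B)=\OO(X^\circ)\simeq\OO(Y^\circ),
\]
which defines $g$. The two actions of $\OO(B)$ on the kernel agree, so $f(x)=g(y)$ for $(x,y)\in Z\cap(X^\circ\times Y^\circ)$. This set is proper over $B$ and surjects onto $Y^\circ$. Thus $g$ is proper, and it has connected fibres since $g_*\OO_{Y^\circ}=\OO_B$. After shrinking $B$ again, $g$ is smooth.

An $\OO(B)$-linear structure on a dg category is a map of $E_2$-algebras from $\OO(B)$ to its Hochschild cochains. Here there is no negative Hochschild cohomology, so such a map is determined by its effect on $HH^0$. The restricted equivalence is therefore $\OO(B)$-linear, and (2) follows from \cite[Theorems~8.9 and~8.15]{Toe07}.

For (3), observe that if we compose two kernels after inserting a sufficiently ample line bundle on the middle factor, the support of the result is the composite of the supports. Indeed, the support of a tensor product of perfect complexes is the intersection of their supports, and Serre's theorems apply to its cohomology sheaves. Hence $Z_k=Z\circ(Z^t\circ Z)^k$ is the support of the kernel of an equivalence $D^b(X)\simeq D^b(Y)$ for every $k$. These closed sets cover the irreducible variety $W$, so one of them contains it. On any normal projective variety mapping to the support of such a kernel, the pull-backs of $K_X^r$ and $K_Y^r$ are isomorphic for some $r>0$ \cite[Lemma~6.9]{Huy06}. This proves (3). Restricting to $X_b\times\{y\}$ gives the last assertion.
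\end{proof}

\subsection{Torsors under abelian varieties and their volumes}

Assume from now on that the fibres of $f$ are abelian varieties, of dimension $d$. So are those of $g$, since a derived partner of an abelian variety is abelian \cite{HN11}. After shrinking $B$, the varieties $X^\circ$ and $Y^\circ$ are torsors under abelian schemes $A$ and $A'$.

Rouquier's theorem states that conjugation by an equivalence identifies the algebraic groups $\operatorname{Aut}^0\times\Pic^0$ of the two varieties \cite{Rou11,PS11}. This identification is defined over the ground field by Galois descent. Applying it to the generic fibres and shrinking $B$, we obtain
\begin{equation}\label{eq:rouquier}
A\times_B\widehat A\simeq A'\times_B\widehat{A'}.
\end{equation}
By Poincar\'e reducibility, we may also assume that there is an isogeny $\varphi:A\to A'$. Choose a nowhere vanishing invariant relative $d$-form $\Omega_Y$ on $A'$ and put $\Omega_X=\varphi^*\Omega_Y$. We regard these as relative volume forms on $Y^\circ$ and $X^\circ$.

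\begin{lem}\label{lem:points}
Let $F$ be a finite extension of $\Q_p$, and let $T$ and $T'$ be derived-equivalent torsors under abelian varieties over $F$. If $T'(F)\neq\emptyset$, then $T(F)\neq\emptyset$.
\end{lem}

\begin{proof}
Let $T$ be a torsor under $J$, and let $a\in\widehat J(F)=\Pic^0_T(F)$. Rouquier's isomorphism sends $(\mathrm{id},a)$ to an $F$-point $(\psi,a')$ of $\operatorname{Aut}^0_{T'}\times\Pic^0_{T'}$. Since $T'$ has a rational point, $a'$ is represented by a line bundle $M$ defined over $F$. Conjugating $M\otimes\psi_*(-)$ by the given equivalence yields an autoequivalence of $D^b(T)$ defined over $F$. Over $\overline F$ it is the tensor product with $a$. Its value on $\OO_T$ is thus a line bundle over $F$ representing $a$.

The obstruction map $\Pic^0_T(F)\to\operatorname{Br}(F)$ is therefore zero. Up to sign, this map is the pairing with $[T]$ under Tate's pairing
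\[
H^1(F,J)\times\widehat J(F)\longrightarrow\operatorname{Br}(F),
\]
which is nondegenerate \cite[Chapter~I, Section~3]{Mil06}. Hence $[T]=0$.
\end{proof}

For a field $k\supset\C$, let $\LL$ be the class of the Lefschetz motive and put
\[
\mathcal M_k=K_0\bigl(DM_{\mathrm{gm}}(k,\Q)\bigr)\bigl[(1-\LL^{-i})^{-1},\ i\geq1\bigr].
\]
Here $K_0(DM_{\mathrm{gm}}(k,\Q))$ is also the Grothendieck ring of rational Chow motives \cite{Bon09}. The class $[V]$ of a $k$-variety is that of its motive with compact support.

Let $b\in B(k((t)))$, and let $v_X(b)=\int_{X_b}|\Omega_X|\in\mathcal M_k$ be the motivic volume of the fibre. It is zero if $X_b$ has no point over the maximal unramified extension. Otherwise $X_b$ has a N\'eron model $\mathcal T$, which is a torsor under the N\'eron model $\mathcal A$ of $A_b$ \cite[Section~6.5]{BLR90}. In that case
\begin{equation}\label{eq:volume}
v_X(b)=\LL^{-d-o}\,[\mathcal T_k],
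\end{equation}
where $o$ is the order of $\Omega_X$ with respect to a generator of the invariant $d$-forms on $\mathcal A$. We define $v_Y(b)$, $\mathcal A'$ and $\mathcal T'$ in the same way.

\begin{prop}\label{prop:volumes}
For every field $k\supset\C$ and every $b\in B(k((t)))$, one has $v_X(b)=v_Y(b)$ in $\mathcal M_k$. Moreover, $X_b$ has a point over an unramified extension if and only if $Y_b$ does.
\end{prop}

\begin{proof}
Let $\Pi$ be the finite Galois set of geometric components of $\mathcal T_k$, taken to be empty if $X_b$ has no unramified point. Define $\Pi'$ similarly. We first show that
\begin{equation}\label{eq:components}
|\Pi^\sigma|=|\Pi'^{\,\sigma}|\qquad\text{for every }\sigma\in\operatorname{Gal}(\overline k/k).
\end{equation}

Choose a pseudo-finite field $k'\supset k$ in which the algebraic closure of $k$ is the fixed field of $\sigma$ \cite[Theorem~23.1.1]{FJ08}. N\'eron models commute with the base change from $k[[t]]$ to $k'[[t]]$, and every geometrically integral $k'$-variety has a rational point. Thus $\Pi^\sigma\neq\emptyset$ if and only if $X_b(k'((t)))\neq\emptyset$, and likewise for $Y_b$.

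The two torsors and the two relative kernels descend to an affine scheme $\mathcal B$ of finite type over $\Z$. The assertion
\[
\text{for all }c\in\mathcal B(F):\qquad X_c(F)\neq\emptyset\iff Y_c(F)\neq\emptyset
\]
is a first-order sentence about the field $F$. It holds in all $p$-adic fields by Lemma~\ref{lem:points}. By the theorems of Ax and Ax--Kochen--Ershov, $k'((t))$ is elementarily equivalent to an ultraproduct of $p$-adic fields \cite{Ax68}. So the sentence holds in $k'((t))$, and $\Pi^\sigma$ is empty exactly when $\Pi'^{\,\sigma}$ is.

When nonempty, these sets are torsors under $C(A_b)^\sigma$ and $C(A'_b)^\sigma$, where $C(-)$ denotes the component group of the N\'eron model. In residue characteristic zero, Grothendieck's pairing identifies $C(\widehat A_b)$ with the Pontryagin dual of $C(A_b)$ \cite[Expos\'e~IX, Section~11]{SGA7}. The invariants and coinvariants of $\sigma$ on a finite abelian group have the same order, so $|C(\widehat A_b)^\sigma|=|C(A_b)^\sigma|$. The same holds for $A'_b$. Now \eqref{eq:rouquier} gives
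\[
|C(A_b)^\sigma|^2=|C(A'_b)^\sigma|^2,
\]
which proves \eqref{eq:components}. The case $\sigma=1$ is the last assertion of the proposition. In general, \eqref{eq:components} says that the two rational permutation representations have the same character. The Artin motives of $\Pi$ and $\Pi'$ are therefore isomorphic.

It remains to compare the other factors in \eqref{eq:volume}. There is an isogeny $\varphi'$ with $\varphi'\varphi=[N]$ for some $N>0$, and $N$ is invertible in $k[[t]]$. Hence $\varphi$ induces an isomorphism on the Lie algebras of the N\'eron models. The two orders $o$ thus agree, and the identity components $G$ and $G'$ of $\mathcal A_k$ and $\mathcal A'_k$ are isogenous.

An isogeny of connected commutative algebraic groups induces an isomorphism of rational motives \cite{AEH15}, hence also of motives with compact support by duality. The same is true of a morphism that becomes an isogeny over a finite extension, since such a base change is conservative. A torsor under $G$ has finite order $m$, and its quotient by $G[m]$ is $G$, so it has the same class as $G$. Applying this over each closed point of the finite \'etale scheme $\Pi$, we obtain
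\[
[\mathcal T_k]=[\Pi]\,[G]=[\Pi']\,[G']=[\mathcal T'_k].\qedhere
\]
\end{proof}

\subsection{Integration along the leaves}

We use the motivic integration of Cluckers and Loeser \cite{CL08} with values in motives, as set up in \cite[Section~2]{LW21}; see also \cite{CH22}. Let $\eta$ be a volume form on $B$, let $S$ be a definable set of points of $B$ over fields $k((t))$, and let $\beta:S\to\Z$ be definable. We need the following form of Fubini's theorem. Whenever the left side converges,
\begin{equation}\label{eq:fubini}
\int_{f^{-1}(S)}\LL^{\beta\circ f}\,|f^*\eta\wedge\Omega_X|=\int_S\LL^{\beta}\,v_X\,|\eta|,
\end{equation}
and the value of the right side in $\mathcal M_\C$ depends only on the values of its integrand, in the rings $\mathcal M_k$, at the points of $S$.

\begin{lem}\label{lem:KS}
If $[X]=[Y]$ in $\mathcal M_\C$, then $h(X)\simeq h(Y)$.
\end{lem}

\begin{proof}
The category of homological motives is idempotent complete and has finite-dimensional morphism spaces. It therefore has the Krull--Schmidt property. Tensor product with $\LL$ permutes the indecomposable objects freely, because it shifts their cohomology. So the Grothendieck group is a free $\Z[\LL^{\pm1}]$-module, and it injects into its localization. Hence $h(X)$ and $h(Y)$ have the same class in this group, that is, the same indecomposable summands.
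\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leaves}]
Shrink $B$ so that it has a volume form $\eta$, and put $\omega_X=f^*\eta\wedge\Omega_X$ and $\omega_Y=g^*\eta\wedge\Omega_Y$. A point $x\in X^\circ(k((t)))$ extends to an arc on $X$. Let $\alpha_X(x)$ be the order along this arc of the rational section $\omega_X$ of $K_X$. The standard measure on arcs is
\[
\mu_X=\LL^{\alpha_X}|\omega_X|,
\]
and its total mass is $\LL^{-n}[X]$, since the arcs contained in $X\setminus X^\circ$ have measure zero. We use the same notation on $Y$.

The isomorphism of Proposition~\ref{prop:leaves}(3) sends $p^*\omega_X^r$ to $u\,q^*\omega_Y^r$, where $u$ is a unit on $W$, hence comes from $B$. Points of $W$ over valued fields extend to arcs on $\widetilde W$. Thus, for points $x$ and $y$ over the same $b$, possibly defined over a finite extension of $k((t))$,
\begin{equation}\label{eq:orders}
r\bigl(\alpha_X(x)-\alpha_Y(y)\bigr)=\ord u(b).
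\end{equation}
Fixing $y$ or $x$ shows that $\alpha_X=\beta_X\circ f$ and $\alpha_Y=\beta_Y\circ g$ for rational-valued functions $\beta_X,\beta_Y$ of $b$. Their denominators are bounded, since the fibres have points of bounded degree. They are definable by quantifier elimination for algebraically closed valued fields.

Let $S$ be the set where both are integers. By the last assertion of Proposition~\ref{prop:volumes}, $S$ contains the image of every $k((t))$-point of $X^\circ$ or $Y^\circ$. For $e\in\Z$, let $S_e\subset S$ be the subset where $\ord u=re$. Formulas \eqref{eq:fubini} and \eqref{eq:orders}, with Proposition~\ref{prop:volumes}, give
\begin{equation}\label{eq:measures}
\mu_X\bigl(f^{-1}(S_e)\bigr)=\LL^{e}\,\mu_Y\bigl(g^{-1}(S_e)\bigr)\qquad\text{in }\mathcal M_\C.
\end{equation}

We claim that $u$ is constant. Recall that the measure of a set of arcs of codimension $c$ has a virtual Poincar\'e series of degree $-2c$. If $u$ is not constant, $f^*u$ has a pole along a prime divisor of $X$. The arcs transverse to this divisor at a general point form a set of codimension one, contained in $f^{-1}(S_e)$ for some $e\leq-1$. The left side of \eqref{eq:measures} then has degree at least $-2$. On the other hand, an arc in $g^{-1}(S_e)$ is centred on the divisor of $g^*u$, so this set has codimension at least one. The right side has degree at most $2e-2\leq-4$, a contradiction.

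Thus $S=S_0$, and \eqref{eq:measures} reads $[X]=[Y]$. Lemma~\ref{lem:KS} gives $h(X)\simeq h(Y)$.

It remains to check the hypothesis in the two stated cases. Let $T$ be a general leaf, of dimension $d$. In case (1), there are $d$ holomorphic one-forms whose product is nonzero on $T$. Since $K_T$ is torsion, this product vanishes nowhere. So $T$ has trivial tangent bundle and is an abelian variety. In case (2), $K_X|_T=K_T$ is torsion, so the maps defined by multiples of $\pm K_X$ contract $T$. Hence $d\leq1$, and $T$ is a point or an elliptic curve.
\end{proof}

\section{Derived equivalences of fourfolds}

\subsection{Homological motives}\label{subsec:fourfolds}

Let $F$ be the cohomological transform of $\Phi$. For an indecomposable homological motive $M$, write $a_X(M)$ for its multiplicity in $h(X)$. We abbreviate $M\otimes\LL^i$ to $M\LL^i$.

\begin{lem}\label{lem:multiplicities}
In any dimension, for every indecomposable $M$:
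\begin{enumerate}
\item $\sum_ia_X(M\LL^i)=\sum_ia_Y(M\LL^i)$;
\item $a_X(M)=a_Y(M)$ if $H^{0,q}(M)\neq0$ for some $q\in\{0,1,2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Work modulo the radical of the category of homological motives. The space $\bigoplus_i\operatorname{Hom}(M\LL^i,h(X))$ then has dimension $\sum_ia_X(M\LL^i)$ over the division algebra $\operatorname{End}(M)$. The Mukai vectors of the kernel and of its inverse identify it with the corresponding space for $Y$. This proves (1).

For (2), fix an ample class $\ell$ on $X$ and consider
\[
\Theta_z(\beta)=e^{-z\ell}\cup F^{-1}\bigl(\beta\cup F(e^{z\ell})\bigr).
\]
By \cite[Proposition~2.1 and Theorem~1]{Abu26}, it maps $H^{0,q}(Y)$ to $H^{0,q}(X)$ for all $z$, and isomorphically for $z=\sqrt{-1}$ and $q\leq2$. As it is polynomial in $z$, it is also an isomorphism in these degrees for some integer $z$. It is then a rational algebraic correspondence. Its component of degree zero is a morphism $u:h(Y)\to h(X)$ that is bijective on $H^{0,q}$. The inverse equivalence gives such a morphism $v$ in the other direction.

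By Fitting's lemma, $h(X)=N\oplus N'$ with $uv$ invertible on $N$ and nilpotent on $N'$. Then $H^{0,q}(N')=0$, and $N$ is a summand of $h(Y)$. Hence $a_X(M)\leq a_Y(M)$, and equality follows by symmetry.
\end{proof}

\begin{lem}\label{lem:polarization}
Let $M$ be a summand of the motive of a fourfold $V$, with cohomology only in degree three. There is a morphism $M\to M^\vee\LL^3$ that is bijective on cohomology.
\end{lem}

\begin{proof}
Let $L$ be multiplication by an ample class. The inverse of $L^3:H^1(V)\to H^7(V)$ is algebraic \cite[Appendix to Section~2]{Kle68}. So is the projector $e=L(L^3)^{-1}L^2$ of $H^3(V)$ onto $LH^1(V)$ along the primitive part. By the Hodge--Riemann relations, the algebraic form $\int_V\alpha\cup L(1-2e)\beta$ is, up to sign, a polarization of $H^3(V)$. It is therefore nondegenerate on the Hodge substructure $H^3(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fourfolds}]
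Multiplying both varieties by a projective space, whose class can be cancelled as in Lemma~\ref{lem:KS}, we may assume $n=4$. Put $M^*=M^\vee\LL^4$. Poincar\'e duality gives $a_X(M^*)=a_X(M)$, and the same on $Y$. Call $M$ \emph{unbalanced} if $a_X(M)\neq a_Y(M)$. We must show that there is no such $M$.

Let $M$ be unbalanced. By Lemma~\ref{lem:multiplicities}(2), $H^0(M)=H^1(M)=0$ and $H^2(M)$ consists of divisor classes. A nonzero divisor class, together with a curve on which it has nonzero degree, splits off a copy of $\LL$. So either $H^2(M)=0$ or $M=\LL$. In particular, $\LL$ is the only possible unbalanced motive that contributes to $b_2$. Since $b_2(X)=b_2(Y)$ by \cite{Ant26}, it is not unbalanced. Applying all this to $M^*$ as well, we find that every unbalanced motive has cohomology only in degrees $3$, $4$ and $5$.

By Lemma~\ref{lem:multiplicities}(1), an unbalanced motive has a distinct twist that is also unbalanced. The unbalanced members of its twist class must therefore be exactly $M$ and $M\LL$, with $M$ concentrated in degree three. Both occur in $h(X)\oplus h(Y)$, and hence so does $M'=(M\LL)^*=M^\vee\LL^3$.

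Lemma~\ref{lem:polarization} gives morphisms $M\to M'$ and $M'\to M$ that are bijective on cohomology. Their composites are invertible by the Cayley--Hamilton theorem, so $M\simeq M'$. Consequently
\[
a_X(M\LL)=a_X(M')=a_X(M),
\]
and the same holds on $Y$. Lemma~\ref{lem:multiplicities}(1) now gives $2a_X(M)=2a_Y(M)$, a contradiction.
\end{proof}

\subsection{Cup product and the degree map}\label{subsec:kummer}

Let $A$ be an abelian surface and $K\subset A^{[3]}$ its generalized Kummer fourfold. It resolves $N/\mathfrak S_3$, where $N=\{x_1+x_2+x_3=0\}\subset A^3$. For $\gamma\in H^\bullet(A,\Q)$, let $\mu(\gamma)$ be the class on $K$ induced by $\sum_ip_i^*\gamma$. Let $j:\widetilde E\to K$ be a resolution of the exceptional divisor, and let $\rho:\widetilde E\to A$ record the double point $x$ of the cycle $2[x]+[-2x]$. Put $\nu(\alpha)=j_*\rho^*\alpha$ for $\alpha\in H^1(A,\Q)$.

Write $V=H_1(A,\Q)=H^3(A,\Q)$. A class $t\in H^2(A,\Q)$ is an alternating form on $V$. It also defines the form $\widehat t(\alpha,\alpha')=\int_At\alpha\alpha'$ on $V^*=H_1(\widehat A,\Q)$. The map $t\mapsto\widehat t$ is a Hodge isometry from $H^2(A,\Q)$ to $H^2(\widehat A,\Q)$, and its inverse is the same construction for $\widehat A$.

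\begin{lem}\label{lem:kummer}
The maps $\mu$ and $\nu$ identify $H^3(K,\Q)$ with $V\oplus V^*$, compatibly with Hodge structures up to Tate twists. For $t\in H^2(A,\Q)$, the form $\int_K\mu(t)\cup-\cup-$ on this space is
\[
\epsilon\,t\oplus(-12)\,\widehat t,
\]
where the sign $\epsilon$ does not depend on $A$.
\end{lem}

\begin{proof}
For $\beta,\beta'\in H^3(A)$, we have
\[
\int_K\mu(t)\mu(\beta)\mu(\beta')=\frac16\sum_{i,k,l}\int_Np_i^*t\;p_k^*\beta\;p_l^*\beta'.
\]
Only the six terms with distinct indices can be nonzero, and they are equal. Each is the integral over $A\times A$ of $\beta\boxtimes\beta'$ against the pull-back of $t$ by addition, which is $\epsilon\,t(\beta,\beta')$.

The classes $j^*\mu(\gamma)$ are pulled back from $A$, so the mixed terms vanish for degree reasons. Moreover $j^*\mu(t)=(1+1+4)\rho^*t$. Away from the fibres over finitely many points of $N/\mathfrak S_3$, the exceptional divisor is a smooth $\mathbb P^1$-bundle whose normal bundle has degree $-2$ on the fibres. Since $\mu(t)$ has a representative vanishing near the excluded fibres,
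\[
\int_K\mu(t)\nu(\alpha)\nu(\alpha')=-12\int_At\alpha\alpha'.
\]
The resulting form is nondegenerate for general $t$, and $b_3(K)=8$. This gives the identification.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kummer}]
Let $\widehat K$ be the generalized Kummer fourfold of $\widehat A$. Magni proved that $K$ and $\widehat K$ are derived equivalent whenever $A$ has a polarization of exponent prime to $3$ \cite{Mag22}. This applies to our polarization $\ell$, of type $(1,5)$.

Let $T=\ell^\perp\subset H^2(A,\Q)$. As $A$ is very general, the Hodge endomorphisms of $V$ and of $T$ are scalars, and $\mu(T)$ is the transcendental part of $H^2(K,\Q)$. Identify $V$ with $V^*$ by $v\mapsto\iota_v\ell$. Contracting the identity $\ell^2/2=5\,[\mathrm{pt}]$ with $v$ and $v'$ and multiplying by $t\in T$ gives
\[
\widehat t(\iota_v\ell,\iota_{v'}\ell)=-5\,t(v,v').
\]
Both third cohomology groups are now identified with $V\otimes\Q^2$. By Lemma~\ref{lem:kummer}, the forms defined by $\mu(t)$ on $K$ and by $\mu(\widehat t)$ on $\widehat K$ are, respectively,
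\[
t\otimes\langle\epsilon,60\rangle\qquad\text{and}\qquad t\otimes\langle-5\epsilon,-12\rangle.
\]

Suppose that $U:H^\bullet(K,\Q)\to H^\bullet(\widehat K,\Q)$ preserves the product, the Hodge structures and the degree map. By the Fujiki relation, it preserves the square of the Beauville--Bogomolov form. It thus preserves the form itself, whose signature is $(3,4)$. On $\mu(T)$ this form is the intersection form of $A$, so $U\mu(t)=\pm\mu(\widehat t)$ for $t\in T$. On $H^3$, we have $U=1\otimes w$ with $w\in GL_2(\Q)$. It follows that
\[
\langle\epsilon,60\rangle\simeq\pm\langle-5\epsilon,-12\rangle
\]
as rational quadratic forms. Over $\Q_5$, the units represented by the first form are squares modulo $5$. Those represented by the second are $\pm12$ times squares modulo $5$, hence non-squares. This is a contradiction.
\end{proof}

\subsection{A conditional lift to Chow motives}\label{subsec:chow}

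\begin{prop}
In the situation of Theorem~\ref{thm:leaves} or Theorem~\ref{thm:fourfolds}, assume that the homologically trivial self-correspondences of degree zero of $X$ and of $Y$ are nilpotent. Then the rational Chow motives of $X$ and $Y$ are isomorphic.
\end{prop}

\begin{proof}
We argue as in \cite[Section~3.3]{Abu26}. Lift the isomorphism $h(X)\simeq h(Y)$ and its inverse to Chow correspondences. Both composites differ from the identity by nilpotent elements, so they are invertible. Each lift is therefore an isomorphism.
\end{proof}

\begin{thebibliography}{AAFH21}\small
\bibitem[Abu26]{Abu26} R.~Abuaf, \emph{Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties}, arXiv:2611.11708.
\bibitem[Abu26b]{AbuSig} R.~Abuaf, \emph{Hirzebruch signature theorem on Hochschild homology, with applications to derived invariance of Hodge numbers}, arXiv:2609.08917.
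\bibitem[AAFH21]{AAFH21} N.~Addington, B.~Antieau, S.~Frei, K.~Honigs, \emph{Rational points and derived equivalence}, Compos. Math. 157 (2021).
\bibitem[AEH15]{AEH15} G.~Ancona, S.~Enright-Ward, A.~Huber, \emph{On the motive of a commutative algebraic group}, Doc. Math. 20 (2015).
\bibitem[Ant26]{Ant26} B.~Antieau, \emph{Hodge numbers are derived invariants for complex fourfolds}, online note, 31 July 2026.
\bibitem[Ax68]{Ax68} J.~Ax, \emph{The elementary theory of finite fields}, Ann. of Math. 88 (1968).
\bibitem[Bon09]{Bon09} M.~Bondarko, \emph{Differential graded motives: weight complex, weight filtrations and spectral sequences for realizations; Voevodsky versus Hanamura}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[BLR90]{BLR90} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem[CP19]{CP19} F.~Caucci, G.~Pareschi, \emph{Derived invariants arising from the Albanese map}, Algebr. Geom. 6 (2019).
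\bibitem[CH22]{CH22} R.~Cluckers, I.~Halupczok, \emph{Evaluation of motivic functions, non-nullity, and integrability in fibers}, Adv. Math. 409 (2022).
\bibitem[CL08]{CL08} R.~Cluckers, F.~Loeser, \emph{Constructible motivic functions and motivic integration}, Invent. Math. 173 (2008).
\bibitem[FJ08]{FJ08} M.~Fried, M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.
\bibitem[FV21]{FV21} L.~Fu, C.~Vial, \emph{A motivic global Torelli theorem for isogenous K3 surfaces}, Adv. Math. 383 (2021).
\bibitem[GWZ20]{GWZ20} M.~Groechenig, D.~Wyss, P.~Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. 221 (2020).
\bibitem[Huy06]{Huy06} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford, 2006.
\bibitem[HN11]{HN11} D.~Huybrechts, M.~Nieper-Wi{\ss}kirchen, \emph{Remarks on derived equivalences of Ricci-flat manifolds}, Math. Z. 267 (2011).
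\bibitem[Kaw02]{Kaw02} Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. 61 (2002).
\bibitem[Kle68]{Kle68} S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.
\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[LW21]{LW21} F.~Loeser, D.~Wyss, \emph{Motivic integration on the Hitchin fibration}, Algebr. Geom. 8 (2021).
\bibitem[Mag22]{Mag22} P.~Magni, \emph{Derived equivalences of generalized Kummer varieties}, arXiv preprint, 2022.
\bibitem[MSY26]{MSY26} D.~Maulik, J.~Shen, Q.~Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.
\bibitem[Mil06]{Mil06} J.~Milne, \emph{Arithmetic duality theorems}, second edition, 2006.
\bibitem[Orl05]{Orl05} D.~Orlov, \emph{Derived categories of coherent sheaves and motives}, Russian Math. Surveys 60 (2005).
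\bibitem[PS11]{PS11} M.~Popa, C.~Schnell, \emph{Derived invariance of the number of holomorphic $1$-forms and vector fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[Rou11]{Rou11} R.~Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu 10 (2011).
\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.
\bibitem[To\"e07]{Toe07} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).
\end{thebibliography}
\end{document}
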